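\documentclass[11pt]{article}
\usepackage[letterpaper,margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[ruled,noend,linesnumbered]{algorithm2e}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dd}{\mathinner{.\,.}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ot}{\tilde{\mathcal{O}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ted}{\mathsf{ted}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\gap}{\mathsf{gap}}
\newcommand{\lf}{\mathsf{l}}
\newcommand{\rt}{\mathsf{r}}
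\newcommand{\up}{^{\uparrow}}
\newcommand{\dn}{^{\downarrow}}
\newcommand{\compute}{\mathsf{compute}}
\newcommand{\complete}{\mathsf{complete}}
\newcommand{\update}{\mathsf{update}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}

\title{Weighted Tree Edit Distance: Approximation in Matrix Multiplication Time \& Connection to Triangle Detection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given two ordered forests with at most $n$ nodes each, and arbitrary non-negative costs for deleting, inserting and relabeling nodes, the \emph{weighted tree edit distance} problem asks for the cost of their cheapest alignment. Solving it exactly is equivalent to all-pairs shortest paths. For arbitrary costs, no faster approximation algorithm was known, whatever the ratio.

We give a randomized $(1+\eps)$-approximation that runs in $\Ot(\eps^{-6}n^{\omega})$ time, where $\omega$ is the exponent of Boolean matrix multiplication. With current bounds, this is $\Oh(\eps^{-6}n^{2.251})$. For polynomially bounded integer costs, the same time suffices to approximate the distances between all pairs of subtrees.

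We also prove matching lower bounds. Approximating the distance within any factor is as hard as detecting a triangle in an $n$-vertex graph. Doing so for all pairs of subtrees is as hard as multiplying two $n\times n$ Boolean matrices.
\end{abstract}

\section{Introduction}
RNA secondary structures, XML documents and syntax trees are all ordered trees, and two such objects are usually compared by editing one into the other. In the \emph{weighted tree edit distance} problem, which goes back to Tai~\cite{Tai79}, each deletion, insertion and relabeling of a node has its own cost. These costs need not form a metric. They may be negative log-likelihoods, for example, or they may forbid some edits and make others free.

Exact algorithms improved from $\Oh(n^6)$ to $\Oh(n^3)$ time over three decades~\cite{Tai79,ZS89,Kle98,DMRW09}. The problem is now known to be equivalent to all-pairs shortest paths (APSP)~\cite{BGMW20,NPSVXY25}. It therefore inherits the recent truly subcubic APSP algorithms~\cite{AV26,SY26,BZ26}, whose exponents are still close to~$3$. For \emph{unit} costs, approximation is much faster: Boroujeni, Ghodsi, Hajiaghayi and Seddighin~\cite{BGHS19} achieve ratio $1+\eps$ in $\Ot(\eps^{-3}n^2)$ time.

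Does approximation also help when the costs are arbitrary? For strings, it does not. Gorbachev~\cite{Gor26} showed that every ratio then requires essentially the quadratic time of the exact algorithm. For trees, to the best of our knowledge, nothing was known between this quadratic lower bound and the APSP upper bound. We close this gap.

\medskip\noindent{\bf Upper Bound.}
We compute a $(1+\eps)$-approximation for arbitrary non-negative costs in $\Ot(\eps^{-6}n^\omega)$ time. The bound does not depend on the magnitude of the costs.

The key idea comes from the approximate scored parser of Kociumaka and Saha~\cite{KS}. They observe that the two factors of a $(\min,+)$ product in Valiant's dyadic recursion~\cite{Val75} can be treated differently. One factor always belongs to a lower level than the result. Rounding this factor multiplicatively compounds the error only $\Oh(\log n)$ times, and it leaves few enough distinct values for Boolean matrix multiplication to apply. The other factor may be passed along $\Omega(n)$ times and has to be kept far more accurately. Handling it costs a polynomial overhead, and their parser takes $\Ot(\eps^{-2}n^{2.491})$ time.

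We make the same distinction between the chain of nodes matched along two heavy paths and the subtrees hanging off that chain. Only the latter are rounded. To avoid the overhead, we use a freedom that a parser does not have: any matched pair of nodes can be unmatched, at the price of deleting both. We show that, after unmatching pairs of small total cost, each step of the dyadic recursion involves only $\Ot(1/\eps)$ rows and columns of the dynamic programming table. The accurate factor thus becomes a vector instead of a matrix, and binary search handles it exactly.

\medskip\noindent{\bf Lower Bound.}
We reduce triangle detection in a $k$-vertex graph to deciding whether two forests of size $\Oh(k)$ are at distance zero. Hence \emph{any approximation that is polynomially faster than ours would detect triangles polynomially faster than Boolean matrices can be multiplied.} No such algorithm has been found since the work of Itai and Rodeh~\cite{IR78}. For the version that asks for the distances between all pairs of subtrees, we give a reduction from Boolean matrix multiplication itself. For fixed $\eps$, these two problems therefore have the same exponent, unconditionally.

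\subsection{Related Works}
For unit costs, subquadratic algorithms with larger ratios appear in~\cite{SS22,HKNS26}, and the exact distance can be found in $\Ot(n^{(3+\omega)/2})$ time~\cite{NPSVXY25}. The weighted problem has also been studied for small distances~\cite{DGHKS23}. For strings with metric costs, there are subquadratic constant-factor approximations~\cite{MTW26,DKK26,Gor26}.

Several of our tools are known. Heavy paths were brought to this problem by Klein~\cite{Kle98}. We view a chain as two synchronized paths in an alignment graph, following Nogler et al.~\cite{NPSVXY25}. Approximate $(\min,+)$ products are due to Zwick~\cite{Zwi02}, and computing distances along a separator hierarchy follows Cohen~\cite{Coh96}. Our binary search adapts the approach of Czumaj and Lingas~\cite{CL09} to node-weighted triangles, and our random priorities are those of priority sampling~\cite{DLT07}. The lower bounds use caterpillar-shaped trees, as do Bringmann et al.~\cite{BGMW20}, and the second one is an analogue of Lee's theorem for parsers~\cite{Lee02}.

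\section{Preliminaries}
Throughout, $\omega\ge2$ is any constant such that two $n\times n$ Boolean matrices can be multiplied in $\Oh(n^\omega)$ time. One may take $\omega=2.372$~\cite{ADVXXZ25} or, by recent work, any $\omega>9/4$~\cite{OAI26,Pas26}. The $\Ot(\cdot)$ notation hides factors polylogarithmic in $n$. A \emph{$\beta$-approximation} of $x$ is a value in $[x,\beta x]$.

Let $F$ and $G$ be rooted ordered forests with at most $n$ nodes each, and let $F_u$ be the subtree rooted at $u$. We write $F$ as a balanced string with one pair of parentheses per node. The \emph{positions} $[0\dd 2|F|]$ are the places before, between and after the parentheses. The subtree $F_u$ extends from position $\lf(u)$ to position $\rt(u)$. The same notation applies to $G$. For pairs in $F\times G$, we write $(u',v')\prec(u,v)$ if $u'$ and $v'$ are proper descendants of $u$ and $v$, respectively.

A set $M\subseteq F\times G$ is an \emph{alignment} if all $(u,v),(u',v')\in M$ satisfy
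\[\lf(u)<\lf(u')\iff \lf(v)<\lf(v')\qquad\text{and}\qquad \rt(u)<\rt(u')\iff \rt(v)<\rt(v').\]
In other words, $M$ is a matching that preserves ancestry and left-to-right order. We have constant-time access to a cost $w(z)\ge0$ of deleting $z\in F$ or inserting $z\in G$, and to a cost $c(s)\ge0$ of matching a pair $s\in F\times G$. For a set $Z$ of nodes, let $w(Z)=\sum_{z\in Z}w(z)$. We define
\[\cost(M)=\sum_{s\in M}c(s)+w(\{z\in F\cup G: z\text{ is unmatched}\}),\qquad \ted(F,G)=\min_M\cost(M).\]

\begin{problem}[Approximate Tree Edit Distance]\label{prb:one}
Given forests $F,G$ with non-negative real costs and $\eps\in(0,1)$, compute a $(1+\eps)$-approximation of $\ted(F,G)$.
\end{problem}

\begin{problem}[Approximate All-Subtrees Edit Distance]\label{prb:all}
Given forests $F,G$ with integer costs in $[0\dd n^{\Oh(1)}]$ and $\eps\in(0,1)$, compute a $(1+\eps)$-approximation of $\ted(F_u,G_v)$ for every $(u,v)\in F\times G$.
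\end{problem}

\begin{theorem}\label{thm:main}
Problems~\ref{prb:one} and~\ref{prb:all} can be solved in $\Ot(\eps^{-6}n^\omega)$ time, with error probability $\Oh(n^{-2})$.
\end{theorem}

We assume $\eps\ge 1/n$, since otherwise the exact $\Oh(n^4)$-time algorithm of~\cite{ZS89} is fast enough. We call an instance \emph{normalized} if all costs are integers in $[1\dd n^{\Oh(1)}]$. The algorithm is developed for normalized instances, and this assumption is removed at the end of Section~\ref{sec:mult}. That is the only place where real arithmetic is used.

\section{Alignment Graph}
We first recall the exact recurrence, phrased in terms of shortest paths.

For a table $T$ of non-negative values indexed by $F\times G$, the \emph{alignment graph} $H_T$ has the \emph{points} $[0\dd 2|F|]\times[0\dd 2|G|]$ as its vertices. The point $(x,y)$ lies in \emph{column} $x$ and \emph{row} $y$. For $s=(u,v)$, let
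\[\lf(s)=(\lf(u),\lf(v)),\quad \rt(s)=(\rt(u),\rt(v)),\quad \lf^+(s)=\lf(s)+(1,1),\quad \rt^-(s)=\rt(s)-(1,1).\]
There are two kinds of edges.
\begin{itemize}
\item A \emph{step} $(x,y)\to(x+1,y)$ or $(x,y)\to(x,y+1)$ passes one parenthesis. Its length is $w(z)$ for the opening parenthesis of $z$, and $0$ for a closing parenthesis.
\item For each $s\in F\times G$ with $T[s]<\infty$, there is a \emph{jump} $\lf(s)\to\rt(s)$ of length $T[s]$.
\end{itemize}
We write $\dist_T$ for distances in $H_T$. No edge decreases a coordinate, so a path between two points of a rectangle stays in that rectangle.

A \emph{window} is a pair of points of the form $((0,0),(2|F|,2|G|))$, $(\lf(s),\rt(s))$ or $(\lf^+(s),\rt^-(s))$. It delimits two forests: the whole input, two subtrees, or two subtrees without their roots.

For an alignment $M$ and $s=(u,v)\in M$, let $\mu_M(s)$ be the cost of $M\cap(F_u\times G_v)$ as an alignment of $F_u$ with $G_v$. Let $\tau[s]$ be the minimum of $\mu_M(s)$ over all alignments that contain $s$.

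\begin{observation}\label{obs:path}
Let $(p,q)$ be a window that delimits forests $F'$ and $G'$.
\begin{enumerate}[label=(\alph*)]
\item For every alignment $M$ of $F'$ with $G'$, there is a path from $p$ to $q$ whose jumps are the $\prec$-maximal pairs of $M$. If each such jump $s$ is given length $\mu_M(s)$, the path has length $\cost(M)$.
\item $\dist_\tau(p,q)=\ted(F',G')$.
\end{enumerate}
\end{observation}
\begin{proof}
A set of pairs in $F'\times G'$ is the set of jumps of a path from $p$ to $q$ exactly when their subtrees are disjoint and appear in the same order in both forests. The steps of such a path pay $w(z)$ once for each node $z$ outside these subtrees. This proves (a) and the inequality $\dist_\tau(p,q)\le\ted(F',G')$. For the reverse inequality, replace each jump $s$ of a shortest path by an alignment of its two subtrees that attains $\tau[s]$.
\end{proof}

For $s'\prec s$, define $\gap_T(s,s')=\dist_T(\lf^+(s),\lf(s'))+\dist_T(\rt(s'),\rt^-(s))$. By Observation~\ref{obs:path},
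\begin{equation}\label{eq:rec}
\tau[s]=c(s)+\dist_\tau(\lf^+(s),\rt^-(s))\qquad\text{and}\qquad \tau[s]\le c(s)+\gap_\tau(s,s')+\tau[s'].
\end{equation}

\section{Generic Approximate Algorithm}
This section describes which values the algorithm approximates and bounds the resulting error. Section~\ref{sec:mult} shows how to compute these values quickly.

\subsection{Notation}
Join each non-leaf node to one child with the largest subtree. This partitions each forest into \emph{heavy paths}. For a heavy path $P$, let $n_P$ be the size of the subtree rooted at its top node. Every other heavy path $P'$ in that subtree has $n_{P'}\le n_P/2$, and so $\sum_P n_P=\Oh(n\log n)$. We use $P$ for heavy paths of $F$ and $Q$ for heavy paths of $G$. The \emph{rank} of $(P,Q)$ is $\lfloor\log n_P\rfloor+\lfloor\log n_Q\rfloor\le 2\log n$. For an alignment $M$, the set $M\cap(P\times Q)$ is linearly ordered by $\prec$, and we call it a \emph{chain} of $M$.

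Every heavy path is a \emph{segment}. A segment $I$ with $|I|>1$ is split into an upper half $I\up$ and a lower half $I\dn$. Their sizes differ by at most one, and both are segments as well. For $z\in I$, let $\sigma_I(z)$ be the total cost $w$ of $z$ and of the nodes that lie between $z$ and the split.

Each node $z$ independently receives a \emph{priority} $\pi(z)=2^{e}w(z)$, where $e$ is the number of heads before the first tail in a sequence of fair coin tosses. If $\theta\le w(z)$, then $\pi(z)\ge\theta$ always holds. Otherwise it holds with probability between $w(z)/(2\theta)$ and $w(z)/\theta$. Thus, for every $\theta>0$,
\begin{equation}\label{eq:prio}
\Pr[\pi(z)\ge\theta]\le w(z)/\theta\qquad\text{and}\qquad\Pr[\pi(z)<\theta]\le\exp(-w(z)/(2\theta)).
\end{equation}
We fix the parameters
\[\delta=\frac{\eps}{56\ln n},\qquad \eta=\frac{\eps}{12\log n+12},\qquad \alpha=(1+\eta)^2.\]

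\begin{definition}
A node $z\in I$ is \emph{special in $I$} if $\pi(z)\ge\delta\sigma_I(z)$. A pair $(u,v)\in I\times J$ is \emph{special in $(I,J)$} if $u$ is special in $I$ or $v$ is special in $J$.

For $s'\prec s$ in $P\times Q$, there are unique segments $I,J$ with $s\in I\up\times J\up$ and $s'\in I\dn\times J\dn$. We call $(s,s')$ a \emph{link} if both $s$ and $s'$ are special in $(I,J)$. An alignment is \emph{linked} if every two consecutive pairs in each of its chains form a link.
\end{definition}

\subsection{Implementation}
Algorithm~\ref{alg:main} maintains an integer table $T$ of upper bounds on $\tau$, using three procedures.
\begin{description}[leftmargin=3cm,style=sameline]
\item[$\compute(P,Q)$:] Fill in $T$ on $P\times Q$. The symbol $T_0$ denotes the state of $T$ when this call begins. It equals $\infty$ on $P\times Q$ and agrees with $T$ elsewhere, so it needs no copying.
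\item[$\complete(I)$:] Apply the inequality in~\eqref{eq:rec} to all links within $I\times Q$, from the bottom up.
\item[$\update(I,J)$:] Apply it to the links between $I\up\times J\up$ and $I\dn\times J\dn$.
\end{description}
Only distances with respect to $T_0$ are approximated. The term $T[s']$ in Line~\ref{ln:upd} is never rounded.

\begin{algorithm}[ht]
\caption{The generic approximate algorithm.}\label{alg:main}
\SetKwProg{Fn}{Procedure}{:}{}
\Fn{$\compute(P,Q)$}{
  \ForEach{$s\in P\times Q$}{$T[s]:=c(s)+{}$an $\alpha$-approximation of $\dist_{T_0}(\lf^+(s),\rt^-(s))$\label{ln:base}\;}
  $\complete(P)$\;
}\BlankLine
\Fn{$\complete(I)$}{
  \If{$|I|>1$}{
    $\complete(I\dn)$\;
    \lForEach{segment $J$ of $Q$ with $|J|>1$}{$\update(I,J)$}
    $\complete(I\up)$\;
  }
}\BlankLine
\Fn{$\update(I,J)$}{
  \ForEach{$s\in I\up\times J\up$ and $s'\in I\dn\times J\dn$, both special in $(I,J)$}{
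    Let $g$ be an $\alpha$-approximation of $\gap_{T_0}(s,s')$\;
    $T[s]:=\min(T[s],\,c(s)+g+T[s'])$\label{ln:upd}\;
  }
}\BlankLine
Set every entry of $T$ to $\infty$\;
\lForEach{$(P,Q)$ in non-decreasing order of rank}{$\compute(P,Q)$}
\end{algorithm}

\subsection{Correctness}
We first show that the algorithm competes with every linked alignment. We then show that every alignment can be made linked at a small cost.

\begin{lemma}\label{lem:ind}
Algorithm~\ref{alg:main} has the following properties.
\begin{enumerate}[label=(\alph*)]
\item At all times, $T[s]\ge\tau[s]$ for every $s\in F\times G$.
\item Let $M$ be a linked alignment and let $(P,Q)$ have rank $r$. After $\compute(P,Q)$, every $s\in M\cap(P\times Q)$ satisfies $T[s]\le\alpha^{r+1}\mu_M(s)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Property (a) follows from~\eqref{eq:rec} by induction on time, because $T_0\ge\tau$ implies $\dist_{T_0}\ge\dist_\tau$.

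For (b), we first note that the entries in $I\dn\times Q$ are final when $\update(I,J)$ is called. Such an entry is changed only by calls $\update(K,\cdot)$ in which $K\up$ meets $I\dn$. Then either $K\subseteq I\dn$, and the call belongs to $\complete(I\dn)$, or $I\subseteq K\up$, and the call precedes $\complete(K\up)$. In both cases it has already happened.

We use induction on $r$ and, within a chain, induction from the bottom up. Write $\mu=\mu_M$. A pair $s''\in M$ with $s''\prec s$ and $s''\notin P\times Q$ lies on heavy paths of smaller rank, so $T_0[s'']\le\alpha^r\mu(s'')$. Apply Observation~\ref{obs:path}(a) to the window $(\lf^+(s),\rt^-(s))$ and the alignment $\{s''\in M:s''\prec s\}$, whose cost is $\mu(s)-c(s)$. Let $\Pi$ be the resulting path.

If $s$ is the lowest pair of its chain, no jump of $\Pi$ belongs to $P\times Q$. The length of $\Pi$ under $T_0$ is then at most $\alpha^r(\mu(s)-c(s))$, and Line~\ref{ln:base} gives the claim.

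Otherwise, let $s'$ be the next pair of the chain below $s$. Every $s''$ with $s'\prec s''\prec s$ lies in $P\times Q$, so no such pair is in $M$. Hence $s'$ is a jump of $\Pi$. It is the only jump of $\Pi$ in $P\times Q$, since the lower pairs of the chain are not maximal. The parts of $\Pi$ before and after it show that
\[\gap_{T_0}(s,s')\le\alpha^r(\mu(s)-c(s)-\mu(s')).\]
As $(s,s')$ is a link, Line~\ref{ln:upd} is executed for it, with the final value $T[s']\le\alpha^{r+1}\mu(s')$. Therefore
\[T[s]\le c(s)+\alpha^{r+1}(\mu(s)-c(s)-\mu(s'))+\alpha^{r+1}\mu(s')\le\alpha^{r+1}\mu(s).\qedhere\]
\end{proof}

\begin{lemma}\label{lem:link}
Fix an alignment $M^*$ of the two forests delimited by a window. With probability at least $1-n^{-5}$ over the priorities, there is a linked alignment $M\subseteq M^*$ with $\cost(M)\le(1+\frac\eps3)\cost(M^*)$.
\end{lemma}
\begin{proof}
Consider a chain $s_1\succ\dots\succ s_k$ of $M^*$ on $P\times Q$. For $h\in[1\dd k)$, let $N_h$ consist of the nodes of $P$ and $Q$ strictly between $s_h$ and $s_{h+1}$. Set $N_0=N_k=\emptyset$. The nodes of $N_h$ are unmatched in $M^*$. Indeed, the partner of such a node would also lie between $s_h$ and $s_{h+1}$, and the two would form another pair of the chain. Consequently, the nearest matched ancestor of a node in $N_h$ belongs to $s_h$. The sets $N_h$, taken over all chains, are thus disjoint, and their costs sum to at most $\cost(M^*)$.

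A \emph{run} is a sequence $s_i,\dots,s_j$ of consecutive pairs in a chain. With a run we associate the set $Z$ of its nodes, the set $N=N_{i-1}\cup\dots\cup N_j$, and the threshold $\theta=\delta\,w(Z\cup N)$. None of these depends on the priorities. The run is \emph{bad} if
\[w(Z)>\tfrac\eps4\,w(Z\cup N)\qquad\text{and}\qquad \pi(z)<\theta\ \text{ for all }z\in Z.\]
If the first condition holds, then by~\eqref{eq:prio} the second has probability at most $\exp(-w(Z)/(2\theta))\le\exp(-\eps/(8\delta))=n^{-7}$. There are at most $n^2$ runs. Hence, with probability at least $1-n^{-5}$, none of them is bad. We assume this from now on.

Start with $M=M^*$. Whenever two consecutive pairs in a chain of $M$ do not form a link, one of them is not special in the corresponding $(I,J)$, and we remove it. The process ends with a linked alignment.

Let $s_i,\dots,s_j$ be a maximal run of removed pairs, with $Z$, $N$ and $\theta$ as above. Suppose that its pair $s_h=(u,v)$ was removed on account of its neighbor $s_{h'}$ and the segments $(I,J)$. All pairs between $s_h$ and $s_{h'}$ had been removed by then, so $h'\in[i-1\dd j+1]$. The splits of $I$ and $J$ lie between $s_h$ and $s_{h'}$. Hence $\sigma_I(u)$ and $\sigma_J(v)$ count only nodes of $Z\cup N$, and
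\[\pi(u)<\delta\sigma_I(u)\le\theta,\qquad \pi(v)<\delta\sigma_J(v)\le\theta.\]
This holds for every pair of the run. Since the run is not bad, $w(Z)\le\frac\eps4(w(Z)+w(N))$, and so $w(Z)\le\frac\eps3w(N)$. Removing the run raises the cost by at most $w(Z)$. Distinct maximal runs have disjoint sets $N$, so the total increase is at most $\frac\eps3\cost(M^*)$.
\end{proof}

The next lemma is the reason for restricting attention to links.

\begin{lemma}\label{lem:few}
With probability $1-\Oh(n^{-3})$, every segment has $\Oh(\eps^{-1}\log^2n)$ special nodes.
\end{lemma}
\begin{proof}
List one half of a segment $I$ as $z_1,z_2,\dots$, moving away from the split, and let $\sigma_i=\sigma_I(z_i)$. For $i>1$, we have $w(z_i)/\sigma_i=1-\sigma_{i-1}/\sigma_i\le\ln(\sigma_i/\sigma_{i-1})$. As the instance is normalized, $\sum_iw(z_i)/\sigma_i=\Oh(\log n)$. By~\eqref{eq:prio}, the expected number of special nodes in $I$ is $\Oh(\delta^{-1}\log n)$. Priorities are independent, so a Chernoff bound and a union bound over the $\Oh(n)$ segments finish the proof.
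\end{proof}

\section{Multiplicative Approximation}\label{sec:mult}
We now implement Algorithm~\ref{alg:main} with Boolean matrix products. All finite numbers below are integers bounded by $n^{\Oh(1)}$. For the entries of $T$, this holds because Line~\ref{ln:base} can always use a path without jumps. Every distance estimate is at most a constant times the length of some path in an alignment graph.

To \emph{$\zeta$-round} an integer means to round it up to $\lceil\log(1/\zeta)\rceil+1$ significant bits. This gives a $(1+\zeta)$-approximation and leaves $\Oh(\zeta^{-1}\log n)$ possible values.

\begin{fact}[cf.~\cite{Zwi02}]\label{fct:apsp}
In a digraph with $k\le n^{\Oh(1)}$ vertices and edge lengths in $[0\dd n^{\Oh(1)}]$, all distances can be $(1+\zeta)$-approximated in $\Ot(\zeta^{-2}k^\omega)$ time.
\end{fact}
\begin{proof}
Square the length matrix $\lceil\log k\rceil$ times under the $(\min,+)$ product, and $\zeta/(2\lceil\log k\rceil)$-round it before each squaring. A squaring takes one Boolean product for each pair of distinct entry values, and one for each value paired with itself.
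\end{proof}

\begin{fact}[\cite{RS86,Bod96}]\label{fct:sep}
The vertex set $U$ of a graph of treewidth at most $3$ can be partitioned in linear time into $U_1,S,U_2$ so that $|S|\le4$, $|U_1|,|U_2|\le\frac23|U|$, and no edge joins $U_1$ to $U_2$.
\end{fact}

Our first tool approximates many distances of an alignment graph at once.

\begin{lemma}\label{lem:dist}
Let $X\times Y$ be a rectangle in $H_T$ and let $(x_0,y_0)\in X\times Y$. In $\Ot(\eta^{-2}|X||Y|n^{\omega-2})$ time, one can $(1+\eta)$-approximate $\dist_T(p,q)$ for all $p,q\in X\times Y$ such that
\begin{enumerate}[label=(\roman*)]
\item $(p,q)$ is a window, or
\item one of $p,q$ lies in column $x_0$ and the other lies in row $y_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Define an undirected graph $\Gamma_X$ on $X$ as follows. Join consecutive positions. Add the edges $\{0,2|F|\}$, $\{\lf(u),\rt(u)\}$ and $\{\lf(u)+1,\rt(u)-1\}$ for $u\in F$, whenever the two ends are distinct and in $X$. These edges do not cross, so they form an outerplanar graph. Finally, join $x_0$ to every other position. The result has treewidth at most $3$. Define $\Gamma_Y$ in the same way.

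Call two distinct points of $X\times Y$ \emph{neighbors} if in each coordinate they are equal or adjacent. The ends of every edge of $H_T$ in the rectangle are neighbors. So are any two distinct points as in (i) or (ii).

\emph{Decomposition.} We build a tree of \emph{regions} $R=U\times V$ with root $X\times Y$. If $|U|,|V|\le12$, then $R$ is a leaf and we set $S_R=R$. Otherwise we split the larger side, say $U$, by applying Fact~\ref{fct:sep} to the induced subgraph. We set $S_R=S\times V$, and the children of $R$ are $U_1\times V$ and $U_2\times V$. No point of one child has a neighbor in the other. The tree has depth $\Oh(\log n)$, and the sets $S_R$ partition the rectangle.

Let $\partial R$ be the set of points outside $R$ that have a neighbor in $R$, and let $B_R=S_R\cup\partial R$. If $R'$ is a child of $R$, then $\partial R'\subseteq B_R$. Moreover, any two neighbors $p,q$ lie in a common set $B_R$. To see this, take the deepest region $R$ containing both. One of them, say $p$, is in $S_R$. Then either $q\in S_R$, or $q\in S_{R'}$ for a proper descendant $R'$, in which case $p\in\partial R'$.

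We claim that $|B_R|=\Ot(\min(|U|,|V|))$. This is clear for $S_R$. Let $\partial U$ be the set of positions outside $U$ that are adjacent to $U$ in $\Gamma_X$, and define $\partial V$ likewise. These sets consist of separator positions of ancestors, so they have size $\Oh(\log n)$. Also,
\[|\partial R|\le|\partial U||V|+|U||\partial V|+|\partial U||\partial V|.\]
If $\partial U\neq\emptyset$, then $U$ arose from splitting a set of size at least $|V|$, and so $|U|\ge|V|/3-4$. The symmetric statement holds for $\partial V$, and the claim follows.

\emph{Upward pass.} For each region $R$, from the leaves up, form a digraph on $B_R$. It contains the edges of $H_T$ within $B_R$. For each child $R'$ and all $p,q\in\partial R'$, it also contains an edge of length $D_{R'}[p,q]$. Let $D_R$ be the result of applying Fact~\ref{fct:apsp} to this digraph.

By induction, $D_R[p,q]\ge\dist_T(p,q)$. Now take a path between points $p,q\in B_R$ with all interior points in $R$, and cut it at the points of $S_R$. Each piece is a single edge, or it has its interior in one child $R'$ and its ends in $\partial R'$. By induction, $D_R[p,q]$ is at most $(1+\zeta)^{h+1}$ times the length of this path, where $h$ is the height of $R$.

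\emph{Downward pass.} At the root, set $D^*_R=D_R$. For a region $R$ with parent $R'$, form a digraph on $B_R$ with edge lengths $D_R$, and add an edge of length $D^*_{R'}[p,q]$ for all $p,q\in\partial R$. Let $D^*_R$ be the result of applying Fact~\ref{fct:apsp}.

Again $D^*_R[p,q]\ge\dist_T(p,q)$. Cut a shortest path between points of $B_R$ at the points of $\partial R$. A path cannot enter or leave $R$ without visiting $\partial R$, so each piece has its interior in $R$ or both ends in $\partial R$. Each level of this pass therefore adds one factor of $1+\zeta$. It follows that $D_R^*$ approximates all distances within $B_R$ to a factor of $(1+\zeta)^{\Oh(\log n)}$. This is at most $1+\eta$ for a suitable $\zeta=\Theta(\eta/\log n)$.

A region takes $\Ot(\eta^{-2}\min(|U|,|V|)^\omega)=\Ot(\eta^{-2}|R|n^{\omega-2})$ time. Regions of equal depth are disjoint, which gives the stated bound.
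\end{proof}

Our second tool deals with the unrounded values $T[s']$.

\begin{lemma}\label{lem:search}
Let $A,B,C,D$ be Boolean matrices indexed by $V\times X$, $X\times V'$, $V\times X'$ and $X'\times V'$, respectively, where $|X|,|X'|\le a$ and $|V|,|V'|\le b$ for some $a,b=\Oh(n)$. Call $v'\in V'$ a \emph{partner} of $v\in V$ if $(AB)[v,v']=(CD)[v,v']=1$. Given numbers $t(v')$ for $v'\in V'$, one can find, for every $v\in V$, the minimum of $t$ over the partners of $v$ in $\Ot(ab\,n^{\omega-2})$ total time.
\end{lemma}
\begin{proof}
Pad $X$ and $X'$ to size $a$. By splitting into square blocks, a product whose three dimensions are $x\ge y\ge z$, in any order, takes $\Oh(xyz^{\omega-2})$ time.

We first describe a test. Given non-empty sets $S\subseteq V$ and $S'\subseteq V'$, it finds all $v\in S$ that have a partner in $S'$.
\begin{itemize}
\item If $|S'|\le a$, compute $A[S,X]B[X,S']$ and $C[S,X']D[X',S']$ and compare them.
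\item If $|S'|>a$, compute the $a\times a$ matrix $E=B[X,S']\,D[X',S']^{\top}$ and then $A[S,X]E$. An element $v\in S$ has a partner in $S'$ if and only if its rows in $A[S,X]E$ and in $C$ share a $1$.
\end{itemize}
In each of these products, the two largest dimensions multiply to at most $a(|S|+|S'|)$. The test thus takes $\Oh(a(|S|+|S'|)n^{\omega-2})$ time.

Now sort $V'$ by $t$, and use one test to discard the elements of $V$ that have no partner. We then recurse on pairs $(S,S')$ in which $S'$ is an interval of the sorted order that contains the first partner of every $v\in S$. If $S\ne\emptyset$ and $|S'|>1$, we test $S$ against the first half of $S'$. The elements that pass continue with the first half, and the others continue with the second half. At each of the $\Oh(\log n)$ depths, the sets $S$ are disjoint and so are the sets $S'$. Each depth therefore costs $\Oh(ab\,n^{\omega-2})$.
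\end{proof}

For a segment $I$ with top node $z_1$ and bottom node $z_2$, let
\[L_I=[\lf(z_1)\dd\lf(z_2)],\qquad R_I=[\rt(z_2)\dd\rt(z_1)],\qquad a_I=|L_I|+|R_I|.\]
Note that $|I|\le a_I$. Disjoint segments of a heavy path $P$ have disjoint intervals $L_I$ and disjoint intervals $R_I$. Summing over all segments of $P$ thus gives $\sum_Ia_I=\Oh(n_P\log n)$.

\begin{proposition}\label{prp:update}
If $I$ and $J$ have $\Ot(\eps^{-1})$ special nodes, then $\update(I,J)$ can be implemented in $\Ot(\eps^{-6}a_Ia_Jn^{\omega-2})$ time.
\end{proposition}
\begin{proof}
The special pairs of $I\up\times J\up$ form $\Ot(\eps^{-1})$ \emph{lines}, each of the form $\{u\}\times J\up$ or $I\up\times\{v\}$. The same holds for $I\dn\times J\dn$. We handle each of the $\Ot(\eps^{-2})$ choices of an upper and a lower line separately. A link covered by several choices gets the smallest of its approximations. The two paths that make up $\gap_{T_0}(s,s')$ lie in the rectangles $L_I\times L_J$ and $R_I\times R_J$. Up to exchanging $F$ and $G$, there are two cases.

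\emph{Perpendicular lines:} $s\in\{u\}\times J\up$ and $s'\in I\dn\times\{v'\}$. The points $\lf^+(s)$ share a column and the points $\lf(s')$ share a row. The same is true of $\rt^-(s)$ and $\rt(s')$. Two applications of Lemma~\ref{lem:dist} approximate all the gaps. We then execute Line~\ref{ln:upd} directly for these at most $a_Ia_J$ links.

\emph{Parallel lines:} $s=(u,v)$ and $s'=(u',v')$, where $u,u'$ are fixed, $v\in J\up$ and $v'\in J\dn$. Let $v^*$ be the top node of $J\dn$. Every path from $\lf^+(s)$ to $\lf(s')$ visits row $\lf(v^*)$. Indeed, it could skip this row only by jumping over a proper ancestor of $v^*$, and that jump would end beyond row $\lf(v')$. Symmetrically, every path from $\rt(s')$ to $\rt^-(s)$ visits row $\rt(v^*)$. Hence
\[\gap_{T_0}(s,s')=\min_{x\in L_I}\big(A[v,x]+B[x,v']\big)+\min_{x'\in R_I}\big(C[v,x']+D[x',v']\big),\]
where
\begin{align*}
A[v,x]&=\dist_{T_0}\big(\lf^+(u,v),(x,\lf(v^*))\big), & B[x,v']&=\dist_{T_0}\big((x,\lf(v^*)),\lf(u',v')\big),\\
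C[v,x']&=\dist_{T_0}\big((x',\rt(v^*)),\rt^-(u,v)\big), & D[x',v']&=\dist_{T_0}\big(\rt(u',v'),(x',\rt(v^*))\big).
\end{align*}
Each of these matrices holds distances between one column and one row. We approximate them by Lemma~\ref{lem:dist} and $\eta$-round the results. With the rounded matrices, the formula above defines an $\alpha$-approximation $g(v,v')$ of the gap.

For each of the $\Ot(\eps^{-4})$ quadruples $(e_A,e_B,e_C,e_D)$ of finite rounded values, form four Boolean matrices that mark the entries with these values. Apply Lemma~\ref{lem:search} to them with $t(v')=T[u',v']$, and add $e_A+e_B+e_C+e_D$ to every answer. For each $v$, the minimum over all quadruples is exactly $\min_{v'}(g(v,v')+T[u',v'])$, which is what Line~\ref{ln:upd} needs.

In both cases, a choice of two lines takes $\Ot(\eps^{-4}a_Ia_Jn^{\omega-2})$ time.
\end{proof}

\begin{theorem}\label{thm:internal}
For a normalized instance, $(1+\eps)$-approximations of $\ted(F,G)$ and of all values $\ted(F_u,G_v)$ can be computed in $\Ot(\eps^{-6}n^\omega)$ time, with error probability $\Oh(n^{-3})$.
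\end{theorem}
\begin{proof}
Draw the priorities, and abort if the bound of Lemma~\ref{lem:few} fails. Run Algorithm~\ref{alg:main}. Then apply Lemma~\ref{lem:dist} to the whole graph $H_T$, and report the estimates for the $\Oh(n^2)$ windows in question.

By Lemma~\ref{lem:ind}(a) and Observation~\ref{obs:path}(b), no estimate is too small. Fix in advance an optimal alignment for each window. With probability $1-\Oh(n^{-3})$, Lemma~\ref{lem:link} applies to all of them. Let $M$ be the linked alignment that it provides for a window $(p,q)$. Observation~\ref{obs:path}(a) and Lemma~\ref{lem:ind}(b) give $\dist_T(p,q)\le\alpha^{2\log n+1}\cost(M)$. The approximation ratio is therefore at most
\[\alpha^{2\log n+2}(1+\tfrac\eps3)\le \exp(\tfrac\eps3)(1+\tfrac\eps3)\le(1+\tfrac\eps2)(1+\tfrac\eps3)\le1+\eps.\]

In $\compute(P,Q)$, all executions of Line~\ref{ln:base} are served by one application of Lemma~\ref{lem:dist}, to the rectangle spanned by the subtrees of the two top nodes. This rectangle has $\Oh(n_Pn_Q)$ points. The calls to $\update$ satisfy $\sum_{I,J}a_Ia_J=\Ot(n_Pn_Q)$. By Proposition~\ref{prp:update}, the total running time is
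\[\sum_{P,Q}\Ot(\eps^{-6}n_Pn_Qn^{\omega-2})=\Ot(\eps^{-6}n^\omega).\qedhere\]
\end{proof}

It remains to normalize the costs.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We apply Theorem~\ref{thm:internal} with $\eps/2$ in place of $\eps$. We use that an alignment pays at most $2n$ individual costs, and that $(1+\frac\eps2)(1+\frac\eps4)\le1+\eps$.

For Problem~\ref{prb:all}, replace each cost $x$ by $Kx+1$, where $K=\lceil8n/\eps\rceil$. A distance $d$ then gets an estimate $\tilde d$ with $Kd\le\tilde d\le(1+\frac\eps2)(Kd+2n)$. We return $\lfloor\tilde d/K\rfloor$. This is $0$ if $d=0$, and it lies in $[d,(1+\eps)d]$ if $d\ge1$.

For Problem~\ref{prb:one}, let $d=\ted(F,G)$. Let $\lambda_1<\dots<\lambda_k$ be the distinct positive costs; if there are none, then $d=0$. To \emph{try} an index $i$, set $\gamma_i=\eps\lambda_i/(8n)$ and $W=\lceil30n^2/\eps\rceil$, and replace each cost $x$ by $\min(\lfloor x/\gamma_i\rfloor+1,W)$. The resulting estimate $\tilde d_i$ satisfies
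\begin{equation}\label{eq:try}
\gamma_i\tilde d_i\le(1+\tfrac\eps2)(d+\tfrac\eps4\lambda_i).
\end{equation}
We \emph{accept} $i$ if $\tilde d_i<W$. In that case the optimum of the new instance uses no cost equal to $W$, so $\gamma_i\tilde d_i\ge d$. If $d\le2n\lambda_i$, then~\eqref{eq:try} gives $\tilde d_i\le27n^2/\eps$, and $i$ is accepted. In particular, $k$ is accepted.

With $\Oh(\log n)$ tries, binary search finds an accepted index $i$ such that $i=1$ or $i-1$ is rejected. In the latter case $d>2n\lambda_{i-1}$, so an optimal alignment pays some cost of at least $\lambda_i$. In either case, $d=0$ or $d\ge\lambda_i$. If $\gamma_i\tilde d_i<\lambda_i$, then $d=0$, and we return $0$. Otherwise~\eqref{eq:try} rules out $d=0$. Then $d\ge\lambda_i$, and $\gamma_i\tilde d_i$ is a $(1+\eps)$-approximation of $d$.
\end{proof}

\section{Lower Bound}
An approximation within any finite factor tells a zero distance from a positive one. The following theorem therefore applies to every approximation ratio.

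\begin{theorem}\label{thm:lb}
Let $\kappa\ge2$, and consider instances in which every cost is $0$ or $1$.
\begin{enumerate}[label=(\alph*)]
\item If one can decide whether $\ted(F,G)=0$ in $\Oh(n^\kappa)$ time, then a triangle in a $k$-vertex graph can be detected in $\Oh(k^\kappa)$ time.
\item If one can find all $(u,v)$ with $\ted(F_u,G_v)=0$ in $\Oh(n^\kappa)$ time, then two $k\times k$ Boolean matrices can be multiplied in $\Oh(k^\kappa)$ time.
\end{enumerate}
\end{theorem}

We call a node $z$ \emph{mandatory} if $w(z)=1$ and \emph{optional} if $w(z)=0$. A pair $s$ is \emph{compatible} if $c(s)=0$, and every pair not declared compatible has cost $1$. An alignment thus has cost $0$ exactly when it matches all mandatory nodes and uses only compatible pairs.

\subsection{Encoding a Matrix Product}
A \emph{network} is a digraph on $\mathbb{Z}_{\ge0}^2$ in which every edge has the form $(i,j)\to(i+d,j+1)$ with $d\in\{1,2,3\}$. We call this the \emph{$d$-edge} at $(i,j)$. We first encode a product in a network, and then encode the network in two forests.

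\begin{lemma}\label{lem:net}
For Boolean matrices $E_1,E_2$ indexed by $[1\dd k]^2$, there is a network such that, for all $x,z\in[1\dd k]$ and $j>5k$, the vertex $(2x,0)$ reaches $(3j-6z,j)$ if and only if $(E_1E_2)[x,z]=1$. The presence of any edge can be tested in constant time.
\end{lemma}
\begin{proof}
For $h\in\mathbb{Z}$, let \emph{even track} $h$ consist of the vertices $(2h+3j,j)$, and let \emph{odd track} $h$ consist of the vertices $(2h+1+j,j)$. The tracks partition the vertices, with the parity of $i-j$ giving the type. We include all $3$-edges along even tracks and all $1$-edges along odd tracks. A $2$-edge with second coordinate $j$ at its tail leads from even track $h$ to odd track $h+j$, or from odd track $h$ to even track $h-j$. We include the following $2$-edges.
\begin{itemize}
\item If $E_1[x,y]=1$, the one from even track $x$ at $j=k+y-x$. It leads to odd track $k+y$.
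\item If $E_2[y,z]=1$, the one from odd track $k+y$ at $j=k+y+3z$. It leads to even track $-3z$.
\end{itemize}
No edge leads out of a negative even track. A path from even track $x$ to even track $-3z$ must therefore use one edge of each kind, with the same $y$. Conversely, two such edges yield a path, because $0<k+y-x<k+y+3z\le5k$.
\end{proof}

Given a network, we define trees $\cA_i$ and $\cB_j$ of constant size. The tree $\cA_i$ has a mandatory root $f_i$ with three optional leaves. The tree $\cB_j$ has a root $r_j$ with children $\ell_j^1,r'_j$, and $r'_j$ has children $\ell^2_j,\ell^3_j$. The three leaves of $\cB_j$ are mandatory, while $r_j$ and $r'_j$ are optional. For all $i,j$, the compatible pairs are:
\begin{itemize}
\item every leaf of $\cA_i$ with every leaf of $\cB_j$;
\item $(f_i,\ell^1_j)$ and $(f_i,\ell^3_j)$;
\item $(f_i,r_j)$, $(f_{i+1},r'_j)$ and $(f_{i+1},\ell^2_j)$, if the network has the $1$-edge, the $2$-edge and the $3$-edge at $(i,j)$, respectively.
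\end{itemize}

\begin{lemma}\label{lem:channel}
For $i\le i'$ and $j\le j'$, we have $\ted(\cA_i\cdots\cA_{i'-1},\cB_j\cdots\cB_{j'-1})=0$ if and only if $(i,j)$ reaches $(i',j')$ in the network.
\end{lemma}
\begin{proof}
Define the sequences $S^1_h=(r_h)$, $S^2_h=(\ell^1_h,r'_h)$ and $S^3_h=(\ell^1_h,\ell^2_h,\ell^3_h)$. They are the only sets of nodes of $\cB_h$ whose subtrees are disjoint and cover all three leaves.

Suppose that there is a path. For its $d$-edge at $(e,h)$, match $f_e,\dots,f_{e+d-1}$ with $S^d_h$ in order. Any remaining leaves of $\cB_h$ lie below the partner of $f_{e+d-1}$, and we match them with children of $f_{e+d-1}$. The resulting alignment has cost $0$.

Conversely, take an alignment of cost $0$. Every root $f_e$ is matched, and its children can be matched only below its partner. Each leaf of $\cB_h$ is matched, so it lies in the subtree of the partner of some root. The partners of distinct roots have disjoint subtrees. Hence the partners that lie in $\cB_h$ form one of the sequences $S^d_h$. Since order is preserved, the trees $\cB_j,\dots,\cB_{j'-1}$ divide $f_i,\dots,f_{i'-1}$ into consecutive groups. If $\cB_h$ receives $f_e,\dots,f_{e+d-1}$, then compatibility implies that the $d$-edge at $(e,h)$ is present. These edges form the required path.
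\end{proof}

\subsection{Reducing Triangle Detection to Tree Edit Distance}
\paragraph*{Reduction}
Let $E$ be the adjacency matrix of a simple $k$-vertex graph, and let $m=18k$. Build the trees $\cA_i,\cB_j$ for the network of Lemma~\ref{lem:net} with $E_1=E_2=E$. Let $\bar\cA_i,\bar\cB_j$ be the mirror images of the trees for the network with $E_1=E$ and $E_2$ equal to the identity.
\begin{itemize}
\item The forest $F$ has a path of optional nodes $p_0,\dots,p_m$. For $i<m$, the children of $p_i$ are the root of $\cA_i$, the node $p_{i+1}$ and the root of $\bar\cA_i$, in this order.
\item The forest $G$ consists of $m$ \emph{fillers}, a mandatory node $q$, and $m$ more fillers. Below $q$ we place $\cB_0,\dots,\cB_{6k-1}$, a mandatory node $q'$, and $\bar\cB_{6k-1},\dots,\bar\cB_0$, in this order. Below $q'$ we place $2m$ fillers.
\item A filler is an optional leaf that is compatible with the roots of all trees $\cA_i$ and $\bar\cA_i$.
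\item For $x,z\in[1\dd k]$, the pairs $(p_{2x},q)$ and $(p_{m-6z},q')$ are compatible.
\end{itemize}

\begin{lemma}
We have $\ted(F,G)=0$ if and only if the graph contains a triangle.
\end{lemma}
\begin{proof}
An alignment of cost $0$ contains $(p_i,q)$ and $(p_{i'},q')$ for some $i=2x$ and $i'=m-6z$. The nodes below $p_i$ and to the left of $p_{i'}$ form $\cA_i\cdots\cA_{i'-1}$. The nodes below $q$ and to the left of $q'$ form $\cB_0\cdots\cB_{6k-1}$. These two forests can be matched only with each other. By Lemmas~\ref{lem:channel} and~\ref{lem:net}, $E^2[x,z]=1$. The same argument on the right gives $E[x,z]=1$. Thus $x$ and $z$ lie on a triangle.

Conversely, suppose that $E^2[x,z]=E[x,z]=1$. Take the same two pairs, together with the two alignments of cost $0$ that the lemmas provide. The mandatory nodes still unmatched are roots of trees $\cA_e$ and $\bar\cA_e$. At most $m$ of them lie on each side of $p_i$, and at most $2m$ lie below $p_{i'}$. Match them in order with the corresponding fillers.
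\end{proof}

\paragraph*{Time Bound}
Both forests have $\Oh(k)$ nodes, and all costs can be written down in $\Oh(k^2)$ time. This proves Theorem~\ref{thm:lb}(a).

\subsection{Reducing Boolean Matrix Multiplication to All-Subtrees Edit Distance}
\paragraph*{Reduction}
Build the trees $\cA_i,\cB_j$ for the network of the given matrices $E_1,E_2$, and again let $m=18k$. The tree $F$ has nodes $p_0,\dots,p_m$, with $\cA_i$ and then $p_{i+1}$ below $p_i$. The tree $G$ has nodes $q_0,\dots,q_{8k}$, with $q_j$ and then $\cB_j$ below $q_{j+1}$. All nodes $p_i$ and $q_j$ are optional and compatible with nothing.

Without these nodes, $F_{p_i}$ is $\cA_i\cdots\cA_{m-1}$ and $G_{q_j}$ is $\cB_0\cdots\cB_{j-1}$. Lemmas~\ref{lem:channel} and~\ref{lem:net}, with $j=6k+2z$, give
\[\ted(F_{p_{2x}},G_{q_{6k+2z}})=0\iff (2x,0)\text{ reaches }(m,6k+2z)\iff(E_1E_2)[x,z]=1.\]

\paragraph*{Time Bound}
The trees have $\Oh(k)$ nodes. Writing down the costs and reading off the product take $\Oh(k^2)$ time. This proves Theorem~\ref{thm:lb}(b).

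\begin{remark}
Zero costs are not essential. For ratio $\beta$, replace the costs $0$ and $1$ by $1$ and some $W>2\beta n$. Each distance that was zero is then at most $2n$, and every other distance is at least $W$. If every node gets its own label, these costs extend to a symmetric cost function on labels. They also extend to an asymmetric one that obeys the triangle inequality. For this, lower $c(u,v)$ to $\min(c(u,v),w(u)+w(v))$, which changes no distance, and give cost $W$ to all remaining edits.
\end{remark}

\end{document}
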